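# The free boundary in the quenching problem: smoothness and the sharp dimension of the singular set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maximal solutions of $u_t-\Delta u=-u^{\gamma-1}\chi_{\{u>0\}}$ in $n$ space dimensions, for every $0<\gamma<1$. Apart from times at which the whole domain quenches at once, the free boundary is a $C^\infty$ hypersurface outside a set of parabolic Hausdorff dimension at most $n-1$. This bound is optimal. In the plane, the free boundary is smooth outside a set of times of dimension at most $1/2$. For $n\ge3$, the singular set has dimension at most $n-3$ at almost every time.

## 1. Introduction

Fix $0<\gamma<1$ and put
$$\alpha=\frac2{2-\gamma}\in(1,2),\qquad s=2(\alpha-1)=\alpha\gamma\in(0,2).$$
After multiplying $u$ by a constant, the quenching problem (or parabolic Alt–Phillips problem) is
$$u_t-\Delta u=-f(u),\qquad f(u)=\alpha(\alpha-1)u^{\gamma-1}\chi_{\{u>0\}},\qquad u\ge0. \tag{1.1}$$
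It is posed in $D=\Omega\times(0,T)$, where $\Omega\subset\mathbb R^n$ is open and connected. Solutions are not unique [Wi], so one studies the solution selected by penalization.

**Definition.** A *penalized solution* is a smooth $v>0$ with $v_t-\Delta v=-\beta(v)f(v)$, where $\beta:(0,\infty)\to[0,1]$ is smooth and nondecreasing. A *maximal solution* is a locally uniform limit $u$ of penalized solutions $v_j\ge u$ with $\beta_j\to1$ pointwise.

For continuous data $\varphi\ge0$, one takes data $\varphi+\epsilon$ and a cutoff $\beta(v/\epsilon)$ vanishing for $v\le\epsilon$, as in [KU]. The penalized solutions decrease as $\epsilon\downarrow0$ and converge locally uniformly by Lemma 2.1. By comparison, their limit lies above every continuous solution with data $\varphi$.

### Previous results

Phillips [P] proved existence and the optimal gradient bound; see also [DM]. Weiss [W] proved a monotonicity formula and dimension estimates for the free boundary, which apply to these solutions when $\gamma>2/3$. Audrito and Sanz-Perela [AS] extended the formula to all $\gamma$ and proved that the free boundary has Lebesgue measure zero. For fully nonlinear and degenerate diffusions, Araújo, Sá and Urbano [ASU] and Kim and Urbano [KU] obtained existence and growth estimates.

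These works leave open the regularity of the free boundary. To my knowledge, no partial regularity theorem was known for (1.1) with $n\ge2$ and any $\gamma\in(0,1)$.

More is known for neighbouring problems. Flat free boundaries are smooth in the elliptic case [AP, DS, RR, Z], and [AW] proves a flatness theorem for the parabolic Bernoulli problem. For $\gamma=1$, Figalli, Ros-Oton and Serra [FRS] proved that the singular set in the Stefan problem has parabolic dimension at most $n-1$; see also [MR].

### New results

We use the distance $|x-x'|+|t-t'|^{1/2}$, with Hausdorff dimension $\dim_P$. For $z=(x_0,t_0)$ write
$$Q_r(z)=B_r(x_0)\times(t_0-r^2,t_0],\qquad u_{z,r}(x,t)=r^{-\alpha}u(x_0+rx,t_0+r^2t).$$
Let $\Gamma=\partial\{u>0\}\cap D$. A point of $\Gamma$ is *regular* if near it, after a spatial rotation, $\{u>0\}=\{x_n>g(x',t)\}$ with $g\in C^\infty$. The remaining points form the relatively closed *singular set* $\Sigma$.

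Let $U_0=(-st)^{\alpha/2}$, and let $\Sigma_0\subset\Sigma$ be the set of points at which $u_{z,r}\to U_0$ on $\{t\le0\}$ as $r\to0$. Define the set of *total quenching times*
$$\mathcal T=\{t:\ \Omega\times\{t\}\subset\Sigma_0\}.$$
At such a time $u(\cdot,t)\equiv0$. Spatially constant solutions show that these times must be set aside. There are none for the Cauchy problem with compactly supported data (Section 9).

**Theorem A.** *Let $u$ be a maximal solution, with $n\ge1$ and $0<\gamma<1$. Then $\mathcal T$ is at most countable and*
$$\dim_P\big(\Sigma\setminus(\Omega\times\mathcal T)\big)\le n-1 .$$
*Consequently:*

1. *If $n\le2$, the set of times at which $\Gamma$ has a singular point has Hausdorff dimension at most $(n-1)/2$.*
2. *If $n\ge3$, almost every time slice of $\Sigma$ has Hausdorff dimension at most $n-3$.*

*The bound $n-1$ is attained for every $n$ and $\gamma$. The bound $n-3$ is attained when $\gamma$ is close to $1$.*

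In $\{u>0\}$, the function $w=u^{1/\alpha}$ solves
$$w(w_t-\Delta w)=\tfrac s2(|\nabla w|^2-1). \tag{1.2}$$
Call $w\ge0$ an *$L$-solution* if it is $L$-Lipschitz for the parabolic distance and solves (1.2) in $\{w>0\}$. The next theorem requires neither maximality nor a free boundary condition.

**Theorem B.** *There is $\epsilon_0(n,\gamma,L)>0$ with the following property. If $w$ is an $L$-solution near $\overline{Q_1}$, $0\in\Gamma$, and $|w-x_n^+|\le\epsilon_0$ in $Q_1$, then $0$ is regular.*

Both theorems concern the Laplacian. We do not treat the nonlinear diffusions of [KU].

### Method

Standard dimension reduction gives no useful bound on $\Sigma$. The stationary solutions $|x_1|^\alpha$ and $c|(x_1,x_2)|^\alpha$ have singular sets of parabolic dimension $n+1$ and $n$. Both are unstable, but maximality need not pass to blow-up limits. To use the instability we need control at all small scales.

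We obtain this control from the size of $\Sigma$ itself. If $\dim_P\Sigma>n-1$, then at a positive proportion of scales the nearby singular points force a Łojasiewicz-type inequality (Section 5). This gives unique blow-ups at typical points (Section 6). Sections 7 and 8 then exclude each possible blow-up.

Several ideas are borrowed. The improvement of flatness follows the scheme of [D, DS]. The use of energy drops at nearby singular points is inspired by Simon [S], and the counting of scales by [HS]. The instabilities are related to those in [Wi, BG]. Section 8 adapts ideas from semilinear blow-up [HV, V].

## 2. Basic estimates

**Lemma 2.1.** *If $v$ is a penalized solution in $Q_2$ and $w=v^{1/\alpha}\le M$, then in $Q_1$*
$$|\nabla w|^2\le1+Cw^{1/2},\qquad |w(x,t)-w(x,t')|\le C|t-t'|^{1/2}, \tag{2.1}$$
*where $C=C(n,\gamma,M)$.*

*Proof.* Put $p=|\nabla w|^2$. Then $w_t-\Delta w=\frac s2(p-\beta)/w$. Since $\beta\le1$ and $\beta'\ge0$,
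$$p_t-\Delta p\le s\,\nabla w\cdot\nabla p/w-sp(p-1)/w^2 .$$
Let $\eta$ be a cutoff. At a positive maximum of $\eta^2(p-1)w^{-1/2}$ we have $\nabla p/(p-1)=\nabla w/(2w)-2\nabla\eta/\eta$. Applying $\partial_t-\Delta$ to the logarithm gives
$$0\le-\Big(\frac s2+\frac14\Big)\frac p{w^2}+\frac{C\sqrt p}{\eta w}+\frac C{\eta^2}.$$
Hence $\eta^2p\le Cw^2$ at that point, which proves the first bound.

The function $q=w^2$ satisfies
$$q_t-\Delta q=-2+(2-s)(1-p)+s(1-\beta), \tag{2.2}$$
and the right side is bounded. Fix $(x_0,t_0)$, put $w_0=w(x_0,t_0)$, and compare $q$ with
$$w_0^2\pm C\big[w_0\sqrt h+(1+w_0/\sqrt h)(|x-x_0|^2+C(t-t_0))\big].$$
This gives $|q(x_0,t_0+h)-w_0^2|\le C(w_0\sqrt h+h)$, which implies the second bound. ∎

So for a maximal solution, $w$ is locally an $L$-solution and satisfies (2.1). The class of $L$-solutions is closed under rescaling and locally uniform limits. Such convergence is smooth where the limit is positive. Also $\nabla u$ converges locally uniformly, because $|\nabla u|\le Cw^{\alpha-1}$.

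**Lemma 2.2.** *Let $w$ be an $L$-solution, $u=w^\alpha$ and $q=w^2$.*

(a) *If $z\in\overline{\{w>0\}}$, then $\sup_{Q_r(z)}w\ge cr$.*

(b) *Equation (1.1) holds in distributions, and $\int_{Q_r(z)}f(u)\le Cr^n\sup_{Q_{2r}(z)}u$.*

(c) *In distributions, $q_t-\Delta q=-2+\mu$, where $\mu=(2-s)(1-|\nabla w|^2)$ on $\{w>0\}$ and $\mu=2$ on $\{w=0\}$.*

*Proof.* In $\{w>0\}$ we have $q_t-\Delta q\le-s$. So $q-\frac s{2n+1}(|x-x_0|^2+t_0-t)$ is subcaloric there, and the maximum principle gives (a).

Let $h$ be convex, with $h=0$ on $[0,\eta]$, $h'=1$ on $[2\eta,\infty)$ and $h''\le C/\eta$. Then
$$(\Delta-\partial_t)h(u)=h'(u)f(u)+h''(u)|\nabla u|^2 .$$
Both terms are nonnegative, so testing with a cutoff gives the bound in (b). The last term is at most $Cf(u)\chi_{\{\eta<u<2\eta\}}$, which tends to $0$ in $L^1_{loc}$ as $\eta\to0$. This proves (b). For (c), the corresponding term is at most $C\chi_{\{\eta<q<2\eta\}}$. ∎

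**Lemma 2.3.** *Let $w$ be an $L$-solution and let $\psi$ be smooth, with $\nabla\psi(z)\neq0$. If $w-\psi$ attains its minimum over $Q_r(z)$ at $z$, then*
$$w(\psi_t-\Delta\psi)\ge\tfrac s2(|\nabla\psi|^2-1)\quad\text{at }z.$$
*The reverse inequality holds if $z\in\overline{\{w>0\}}$ and $w-\psi$ attains its maximum over $Q_r(z)\cap\overline{\{w>0\}}$ at $z$.*

*Proof.* Only the case $w(z)=0$ needs proof. Rotate so that $\nabla\psi(z)=ke_n$ with $k>0$, and let $w_0$ be a blow-up at $z$. On $\{t\le0\}$ we have $w_0\ge kx_n$ in the first case. In the second, $0\not\equiv w_0\le kx_n^+$ by Lemma 2.2(a).

Let $k_*\in(0,\infty)$ be the infimum, respectively the supremum, of $w_0/x_n$ over $\{x_n>0,\ t\le0\}$. Move an extremizing sequence to $(e_n,0)$ by dilations and translations in $(x',t)$. In the limit, an $L$-solution touches $k_*x_n$ at $(e_n,0)$ from above, respectively from below. Equation (1.2) gives $k\le k_*\le1$, respectively $k\ge k_*\ge1$. ∎

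## 3. Proof of Theorem B

Write $Q_r^+(z)=Q_r(z)\cap\{x_n>0\}$ and $\mathcal A=\partial_t-\Delta-\frac s{x_n}\partial_n$.

**Lemma 3.1.** *Let $\underline\phi\le\overline\phi$ be lower and upper semicontinuous on $Q_1\cap\{x_n\ge0\}$ and bounded by $1$. Suppose that in $Q_1^+$ both equal a classical solution $\phi$ of $\mathcal A\phi=0$. Suppose also that for smooth $P$, at points of $\{x_n=0\}$,*
$$P_n\ge0\ \text{ at local maxima of }\overline\phi-P,\qquad P_n\le0\ \text{ at local minima of }\underline\phi-P. \tag{3.1}$$
*Then $\underline\phi=\overline\phi$. Moreover $|\phi-\phi(0)-a\cdot x'|\le Cr^2$ in $Q_r^+$ for all $r\le1$, for some $|a|\le C$.*

*Proof. Continuity.* Rescale a neighbourhood of a boundary point to $\{|x|<1,\ |t|<1\}$, intersected with the domain. Normalize so that $0\le\underline\phi\le\overline\phi\le1$. By symmetry we may assume $\phi(e_n/2,-1/2)\ge1/2$.

Let $(n+1)h^2=1/32$. Harnack's inequality gives $\phi\ge c$ on $\{x_n=h,\ |x'|^2+t^2\le1/16\}$. On $\{0\le x_n\le h,\ |x'|^2+t^2\le1/16\}$ consider
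$$P=c\big(\tfrac1{32}-|x'|^2-t^2+nx_n^2+hx_n\big).$$
It satisfies $\mathcal AP<0$ and $P_n>0$, and it lies below $\underline\phi$ on the top and sides. Hence $\underline\phi\ge P$. So the oscillation drops by a fixed factor in a fixed smaller neighbourhood. Iteration gives $\underline\phi=\overline\phi$.

*Approximation.* Let $G=\{|x|^2-t\le\frac12,\ t\le0,\ x_n\ge0\}$. Consider polynomials that are even in $x_n$ and have parabolic degree at most $m$. The map $p\mapsto\mathcal A((\frac12+t-|x|^2)p)$ preserves this space. It is injective by the maximum principle (perturb by $\pm\epsilon x_n$), hence bijective.

So every even polynomial agrees on the paraboloid $\{|x|^2-t=\frac12\}$ with an even polynomial solution $H$. By the Stone–Weierstrass theorem and comparison with $H\pm\epsilon x_n$, the function $\phi$ is a uniform limit on $G$ of such solutions.

*Estimates.* For these solutions,
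$$\mathcal AH^2=-2|\nabla H|^2,\qquad \mathcal A|\nabla H|^2=-2|D^2H|^2-2s(H_n/x_n)^2\le-cH_t^2 .$$
For an even cutoff $\eta$, both $\eta^2|\nabla H|^2+CH^2$ and $\eta^2H_t^2+C|\nabla H|^2$ are therefore subsolutions. Iterating bounds all $(x',t)$-derivatives of $H$ near $0$. Finally, $x_n^{-s}(x_n^sH_n)_n=H_t-\Delta'H$ gives $|H_n|\le Cx_n$. The expansion follows. ∎

Say that $w$ is *$\epsilon$-flat in $Q_r(z)$ in direction $e$* if, in that cylinder,
$$((x-x_0)\cdot e-\epsilon r)^+\le w\le((x-x_0)\cdot e+\epsilon r)^+ .$$

**Lemma 3.2.** *There are $r_*,\epsilon_1,C>0$ with the following property. If an $L$-solution with $0\in\Gamma$ is $\epsilon$-flat in $Q_1$ in direction $e_n$, and $\epsilon\le\epsilon_1$, then it is $\epsilon/2$-flat in $Q_{r_*}$ in a direction $e$ with $|e-e_n|\le C\epsilon$.*

*Proof.* Take $\epsilon_j$-flat solutions $w_j$ with $\epsilon_j\to0$, and put $\phi_j=(w_j-x_n)/\epsilon_j$. In $\{w_j>0\}$ we have $|\phi_j|\le1$ and
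$$(\partial_t-\Delta)\phi_j=\tfrac s2(\nabla w_j+e_n)\cdot\nabla\phi_j/w_j .$$
A subsequence converges locally in $Q_1^+$ to a solution of $\mathcal A\phi=0$.

Let $\overline\phi$ be the upper relaxed limit of $\phi_j$ restricted to $\overline{\{w_j>0\}}$. Let $\underline\phi$ be the lower relaxed limit of $\phi_j$ on $Q_1$; it equals $+\infty$ where $x_n<0$. A strict extremum as in (3.1) is a limit of extrema $z_j$ of $\phi_j-P$, and $w_j(z_j)\to0$. Lemma 2.3 with $\psi=x_n+\epsilon_jP$ therefore gives (3.1).

Apply Lemma 3.1, noting that $\phi_j(0)=0$. For large $j$,
$$\big(x_n+\epsilon_j(a\cdot x'-2Cr_*^2)\big)^+\le w_j\le\big(x_n+\epsilon_j(a\cdot x'+2Cr_*^2)\big)^+\quad\text{in }Q_{r_*}.$$
Since $|e_n+\epsilon_ja|=1+O(\epsilon_j^2)$, the conclusion holds for large $j$ if $r_*$ is small. ∎

Higher regularity rests on the following linear estimate.

**Lemma 3.3.** *Given $(1-s)^+<\theta<1$, there are $\delta,C>0$ with the following property. Let $\psi$ be smooth and bounded in $Q_1^+$, with $|\nabla\psi|\le C_\psi x_n^{\theta'-1}$ for some $\theta'>\theta$. Suppose that*
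$$\psi_t-a_{ij}\psi_{ij}-B\cdot\nabla\psi/x_n=g,\qquad |a-I|+|B-se_n|\le\delta,$$
*and that $|g|\le Mx_n^{\theta-2}$ and $|\psi|\le Mx_n^{-2}$. Then $\|\psi\|_{C^\theta(Q_{1/2}^+)}\le CM$ in the parabolic Hölder norm.*

*Proof.* We first show that there are $r_*$ and $\delta$ such that $|\psi|\le1$ and $|g|\le\delta x_n^{\theta-2}$ imply $\operatorname{osc}_{Q_{r_*}^+}\psi\le r_*^\theta$. Take a sequence $\psi_j$ with $\delta_j\to0$. By interior estimates and Lemma 3.1, it suffices to check (3.1) for the relaxed limits.

Suppose $\overline\psi-P$ has a strict local maximum at a boundary point where $P_n<0$. Then $\psi_j-P+\sqrt{\delta_j}\,x_n^\theta$ has local maxima converging to that point. They lie in $\{x_n>0\}$ because $\theta'>\theta$. Since $\theta(\theta-1+s)>0$, the equation at these maxima gives
$$\delta_jx_n^{\theta-2}\ge-C+c/x_n+c\sqrt{\delta_j}\,x_n^{\theta-2},$$
which is impossible for large $j$. Minima are treated in the same way.

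Iterating at boundary points and using interior estimates, we get, whenever $Q_r(z)\subset Q_1$,
$$[\psi]_{C^\theta(Q^+_{r/2}(z))}\le C\big(r^{-\theta}\sup\nolimits_{Q_r^+(z)}|\psi|+M\big).$$
Let $\ell(z)$ be the largest such $r$, and let $A=\sup\ell^2|\psi|<\infty$. Where $x_n\ge\eta\ell$ we have $\ell^2|\psi|\le M\eta^{-2}$. Elsewhere, compare with the point above at height $\eta\ell$. This gives $A\le M\eta^{-2}+C\eta^\theta(A+M)$. For small $\eta$ we obtain $A\le CM$, and the lemma follows. ∎

*Proof of Theorem B.* By continuity and Lemma 2.2(a), $w$ is $C\epsilon_0$-flat in $Q_{1/4}(z)$ for all $z=(x,t)\in\Gamma$ with $|x|\le1/4$ and $|t|$ small. Iterate Lemma 3.2. We find directions $e_z$ with $|e_z-e_n|\le C\epsilon_0$, in which the flatness in $Q_r(z)$ is at most $C\epsilon_0$ and tends to $0$ with $r$.

Suppose $w(x,t)>0$, with $|x|\le1/10$ and $|t|$ small. Let $z=(\bar x,t)$ be a nearest zero at time $t$, at distance $\ell$. Since $w(\cdot,t)>0$ in $B_\ell(x)$, we must have $x=\bar x+\ell e_z$. Interior estimates in $Q_{\ell/2}(x,t)$ give
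$$|\nabla w-e_n|+w|D^2w|\le C\epsilon_0,$$
together with scale-invariant bounds on all higher derivatives.

Thus $\{w>0\}=\{x_n>g(x',t)\}$ near $0$. Define $h=x_n+\phi$, for $x_n>0$, by $w(x',h(x,t),t)=x_n$. Then $g=\phi(x',0^+,t)$ and
$$h_t=\Delta'h-\frac{2\nabla'h\cdot\nabla'h_n}{h_n}+\frac{1+|\nabla'h|^2}{h_n^2}h_{nn}+\frac s{2x_n}\,\frac{h_n^2-1-|\nabla'h|^2}{h_n}.$$
This has the form $\phi_t=x_n^{-1}G(J\phi)$, where $J\phi=(\nabla\phi,x_nD^2\phi)$ and $G$ is smooth near $0$. The linearization at $0$ is $\mathcal A\phi=0$, and $|J\phi|\le C\epsilon_0$.

At each nearby free boundary point, a rotation and a dilation make $\epsilon_0$ as small as we wish. It therefore suffices to prove $g\in C^{m-1}$ when $\epsilon_0$ is small depending on $m$.

Write $\psi=O^*(x_n^{-a})$ if every $x_n^{a+|\iota|+2l}\partial_x^\iota\partial_t^l\psi$ is locally bounded up to $\{x_n=0\}$. Put $a_k=k^2a$, where $0<m^2a<\min(1,s)$. We claim that each $(x',t)$-derivative $\Phi$ of $\phi$ of order $k\le m$ is locally bounded and satisfies $J\Phi=O^*(x_n^{-a_k})$. This holds for $k=0$.

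Assume the claim up to order $k$, and let $\psi$ be a difference quotient of $\Phi$ in $x'$ or $t$. It solves an equation as in Lemma 3.3. The right side is $x_n^{-1}$ times a sum of products. Each product contains a bounded factor and at least two factors $J\Phi_i$, possibly translated or averaged, whose orders $k_i\ge1$ add up to $k+1$. So the right side is $O(x_n^{-1-a_{k+1}})$, uniformly in the step.

Also $|\psi|\le Cx_n^{-2}$ uniformly, by the bound on $J\Phi$ and the equation for $\Phi$. Apply Lemma 3.3 with $\theta=1-a_{k+1}$ and $\theta'=1-a_k$, and let the step tend to $0$. Interior Schauder estimates on cylinders of radius $x_n/2$ complete the induction. Hence $g\in C^{m-1}$. ∎

## 4. Monotonicity and the three models

From now on $u$ is a maximal solution, and until Section 9 we assume $n\ge2$. Fix a compact $K\subset D$ whose closed $4r_0$-neighbourhood lies in $D$. Fix a cutoff $\zeta_0$ equal to $1$ on $B_{r_0}$ and supported in $B_{2r_0}$. For $z\in\Gamma\cap K$ and $r=e^{-\tau/2}$, set
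$$V(y,\tau)=u_{z,r}(y,-1),\qquad \zeta=\zeta_0(ry),\qquad d\rho=(4\pi)^{-n/2}e^{-|y|^2/4}dy .$$
With $\mathcal L=\Delta-\frac y2\cdot\nabla$,
$$V_\tau=\mathcal LV+\tfrac\alpha2V-f(V). \tag{4.1}$$
On the support of $\zeta$, both $V$ and $\nabla V$ have uniform polynomial bounds. Let $F(v)=\int_0^vf$, and define the Weiss energy (compare [W, AS]):
$$e(V)=\tfrac12|\nabla V|^2+F(V)-\tfrac\alpha4V^2,\qquad W(z,r)=\int\zeta^2e(V)\,d\rho+C_0\sqrt r .$$

**Lemma 4.1.** *If $C_0$ is large, then for $r'<r\le r_0$,*
$$W(z,r)-W(z,r')\ge\frac12\int_\tau^{\tau'}\!\!\int\zeta^2V_\tau^2\,d\rho\,d\tau+\sqrt r-\sqrt{r'} .$$

*Proof.* Define $V$ and $e$ from $v_j$, replacing $F(V)$ by $r^{-s}F_j(r^\alpha V)$, where $F_j(v)=\int_0^v\beta_jf$. Then
$$\frac d{d\tau}\int\zeta^2e\,d\rho=\int\Big[-\zeta^2V_\tau^2-2\zeta V_\tau\nabla\zeta\cdot\nabla V+2\zeta\zeta_\tau e+\frac{\zeta^2}{2r^s}\big(sF_j(v_j)-\alpha v_j\beta_jf(v_j)\big)\Big]d\rho .$$
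On a fixed $\tau$-interval and for large $j$, the first three terms contribute at most $-\frac12\int\zeta^2V_\tau^2d\rho+Cr$. The last term tends to $0$ uniformly, because $sF(v)=\alpha vf(v)$. Since $\nabla v_j\to\nabla u$ locally uniformly, lower semicontinuity gives the claim. ∎

Let $\Theta(z)=W(z,0^+)$. If $z_i\in\Gamma\cap K$ and $r_i\to0$, a subsequence of $u_{z_i,r_i}$ converges to a solution $U$. It is nonzero in $Q_1$ by Lemma 2.2(a), and $|\nabla U^{1/\alpha}|\le1$ by (2.1).

Suppose in addition that $W(z_i,\lambda r_i)$ has a limit independent of $\lambda>0$. Then $U$ is self-similar for $t<0$ by Lemma 4.1, and that limit equals $E(U):=\int e(U(\cdot,-1))\,d\rho$.

A *model of type $k$* is a rotation of $U_k$, where
$$U_0=(-st)^{\alpha/2},\qquad U_1=|x_1|^\alpha,\qquad U_2=(c_2|\bar x|)^\alpha,\qquad \bar x=(x_1,x_2),\quad c_2^2=\frac s{2+s}.$$

**Lemma 4.2.** *Let $w=rg(\vartheta)\not\equiv0$ be a stationary $L$-solution in $\mathbb R^2$ with $|\nabla w|\le1$. Up to rotation, $w$ is $x_1^+$, $|x_1|$ or $c_2|\bar x|$.*

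*Proof.* Where $g>0$,
$$g(g''+g)=\tfrac s2(1-g^2-g'^2). \tag{4.2}$$
Hence $H=g^s(1-g^2-g'^2)\ge0$ is locally constant. If $g$ has a zero, then $H=0$ on each arc of positivity. So $g$ is a unit sine arch on each such arc, which gives the first two cases.

If $g>0$ everywhere, then $H>0$ and
$$g''+g=\tfrac s2Hg^{-1-s},\qquad (g^2)''+4g^2=2-(2-s)Hg^{-s}.$$
Suppose $g$ is not constant. Differentiating shows that $g'$ solves $\phi''+p_1\phi=0$ with $p_1>1$, and that $(g^2)'$ solves $\phi''+p_2\phi=0$ with $p_2<4$. By Sturm comparison, consecutive zeros of $g'$ are at distance strictly between $\pi/2$ and $\pi$. So $g'$ has exactly three zeros on the circle. They are simple, so their number is even, a contradiction. Thus $g\equiv c_2$. ∎

## 5. An energy inequality near many singular points

Fix $d'>n-1$. Let $\delta=\delta(n,\gamma)>0$ be small, let $b\ge8$ be a large integer, and put $r_j=b^{-j}$. The *cubes of generation $j$* are the half-open grid boxes with spatial side $\delta r_j$ and duration $(\delta r_j)^2$. Each has $b^{n+2}$ children. Put
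$$\omega_j(z)=W(z,4r_j)-W(z,4r_{j+1})\ge\sqrt{r_j},\qquad N=\lfloor b^{d'}\rfloor+1 .$$

**Proposition 5.1.** *There is $\sigma=\sigma(n,\gamma)\in(\frac12,1)$ with the following property. Let $S\subset\Sigma\cap K$ be compact, with $W(\cdot,r)\to\Theta$ uniformly on $S$. Along a sequence $j\to\infty$, let $z^0,\dots,z^N\in S$ lie in one cube of generation $j$, with $z^1,\dots,z^N$ in distinct children. Put $\omega=\sum_{l=0}^N\omega_j(z^l)$.*

*Then, along a subsequence, $u_{z^0,r_j}$ converges on $\{t\le0\}$ to a model $U$, $\Theta(z^0)\to E(U)$, and*
$$W(z^0,4r_j)\le E(U)+C\omega^\sigma .$$

*Proof.* Write $u$ for $u_{z^0,r_j}$, and $(x_l,t_l)$ for the rescaled points. Constants may depend on the sequence, but not on $j$. We have $\omega\to0$. Passing to a subsequence, the points converge, and $u$ tends to a limit $U$ that is self-similar for $t<0$, with $\Theta(z^0)\to E(U)$.

Put $R=10\sqrt{\log(1/\omega)}$, and write $A\lessapprox B$ for $A\le CR^CB$. Let $d\mathfrak m=e^{|x|^2/4t}\,dx\,dt$, and let $\|\cdot\|$ be the $L^2(\mathfrak m)$ norm on $B_{4R}\times[-4,-1]$.

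**Step 1: approximate symmetries.** Let
$$Y_l=(x-x_l)\cdot\nabla u+2(t-t_l)u_t-\alpha u .$$
Up to a bounded factor, $Y_l$ is $V_\tau$ for the centre $z^l$. On $B_{4R}\times[-4,-1]$, the Gaussian weights for different centres differ by a factor at most $Ce^{C_n\delta R^2}$. Lemma 4.1 gives
$$\|Y_l\|\le C\epsilon,\qquad\text{where }\epsilon^2=\omega^{1-100C_n\delta}.$$
Choose $\delta$ and $\sigma$ so that $\frac12<\sigma<\frac12(1-100C_n\delta)(1+\frac s6)$. Since $W(z^0,4r_j)\le W(z^0,r_j)+\omega$, it suffices to prove
$$W(z^0,r_j)-E(U)\lessapprox\epsilon^{1+s/6}. \tag{5.1}$$
By (2.1) and $\sqrt{r_j}\le\omega$, we also have
$$|\nabla w|^2\le1+\epsilon\quad\text{on }B_{4R}\times[-4,-1]. \tag{5.2}$$

A subspace of $\mathbb R^{n+1}$ of dimension $k$ meets at most $C_nb^k$ closed children if it lies in $\{t=0\}$, and at most $C_nb^{k+1}$ otherwise. Take $b$ so large that $C_nb^{n-1}\le b^{d'}$. Then the span of the limit points either equals $\mathbb R^n\times\{0\}$, or has dimension at least $n-1$ and is not contained in $\{t=0\}$. Note that
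$$Y_0-Y_l=x_l\cdot\nabla u+2t_lu_t.$$

Consider the first case. Linear combinations with bounded coefficients give $\|\nabla u+au_t\|\le C\epsilon$ for some vector $a\to0$. Hence $U=U_0$. On compact sets $u_t$ is bounded away from zero, and the components of $\nabla u+au_t$ and $Y_0$ solve the linearized equation. They are therefore $O(\epsilon)$ there, with all derivatives. Commuting the corresponding vector fields, as in (5.4) below, gives $\nabla u+2au_t=O(\epsilon)$ there. So $a=O(\epsilon)$.

The bound on $Y_0$ gives $\|u_t\|\le C$, and thus $\|\nabla u\|\le C\epsilon$. Since $\max_{v\ge0}(F(v)-\frac\alpha4v^2)=E(U_0)$, we have $e(V)\le\frac12|\nabla V|^2+E(U_0)$. Averaging over $t\in[-2,-1]$ and using monotonicity gives (5.1).

In the second case, choose coordinates $x=(\bar x,x'')\in\mathbb R^2\times\mathbb R^{n-2}$, depending on $j$. Linear combinations with bounded coefficients give a convergent sequence $a\in\mathbb R^2\times\{0\}$ such that
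$$\|Y\|+\|X\|+\|\nabla''u\|\le C\epsilon,\qquad Y=Y_0,\quad X=u_t+a\cdot\nabla u. \tag{5.3}$$
In distributions,
$$(\partial_t+a\cdot\nabla)Y-(x\cdot\nabla+2t\partial_t-\alpha)X=X+u_t. \tag{5.4}$$
So $U$ is stationary, homogeneous, independent of $x''$, and invariant in the direction $\lim a$. By Theorem B it is not a half-space solution. By Lemma 4.2 we may assume $U=U_k$ with $k\in\{1,2\}$.

**Step 2: a lower bound on a fixed annulus.** Use moving polar coordinates $\bar x=2ta+r(\sin\vartheta,\cos\vartheta)$. Then
$$ru_r-\alpha u=Y-x''\cdot\nabla''u-2tX. \tag{5.5}$$
Let $A=\{1\le r\le5,\ |x''|\le1,\ -3\le t\le-1\}$. We claim that there is a rotation $U'$ of $U$ in the $\bar x$-plane with
$$u\ge U'-C\epsilon\ \text{ on }A\cap\{r\le2\},\qquad |a\cdot\nabla U'|\lessapprox\epsilon\ \text{ on }B_{4R}. \tag{5.6}$$

In $\{u>0\}$, the functions $Y$, $X$ and $\nabla''u$ solve the linearized equation. On compact subsets of $\{U>0\}\times[-3,-1]$ they are therefore $O(\epsilon)$, with all derivatives. By (5.4), so are $u_t$ and $a\cdot\nabla u$. On such sets, $g=w/r$ has derivatives $O(\epsilon)$ in $(r,x'',t)$, and it solves (4.2) up to $O(\epsilon)$.

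*Type 2.* Here $a\to0$, so these estimates hold on all of $A$. The linearization of (4.2) at $c_2$ is $\phi''+(2+s)\phi=0$. It has no nonzero $2\pi$-periodic solution, since $2<2+s<4$. Hence $g=c_2+O(\epsilon)$. Also $a\cdot\nabla u=O(\epsilon)$ on $A$ forces $a=O(\epsilon)$. This proves (5.6) with $U'=U$.

*Type 1.* The functions $(\sin\vartheta)^{-s}-2^{s/2}$ and $\cos2\vartheta$ have the same sign on $(0,\pi)$. So we can fix $\vartheta_0\in(0,\pi/8)$ with
$$\int_{\vartheta_0}^{\pi-\vartheta_0}(\sin\vartheta)^{-s}\cos2\vartheta\,d\vartheta>0 .$$
On each circle of $A$, consider the two *main arcs* $\{|\sin\vartheta|\ge\sin\vartheta_0\}$. The first integral of (4.2) gives $\mu=Hg^{-s}+O(\epsilon)$ on each of them, with $H$ constant on the arc. Moreover $g\to|\sin\vartheta|$. By (5.2), $\mu\ge-2\epsilon$ everywhere, so $H\ge-C\epsilon$. Off the main arcs, $\cos2\vartheta\ge1/2$. Therefore, on each circle,
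$$\int|\mu|\,d\vartheta\le C\int\mu\cos2\vartheta\,d\vartheta+C\epsilon. \tag{5.7}$$

Let $m(\vartheta)$ and $\bar\mu(\vartheta)$ be the averages of $g^2$ and $\mu$ in $(r,x'',t)$. We average against a fixed smooth probability density, compactly supported in the interior of the range defining $A$.

Relations (5.3)–(5.5) hold locally for $q=r^2g^2$, with $2$ in place of $\alpha$. In particular, $(g^2)_r$ and $\nabla''g^2$ are $O(\epsilon)$ in $L^2(A)$, and $q_t=O(\epsilon)$ in the space-time $H^{-1}$ norm. Averaging Lemma 2.2(c) gives
$$m''+4m=2-\bar\mu+O(\epsilon)\quad\text{in }H^{-1}(S^1).$$
Test with $\cos2\vartheta$ and use (5.7). The average of $\int|\mu|\,d\vartheta$ is then $O(\epsilon)$. Consequently
$$m=\tfrac12-c\cos2(\vartheta-\vartheta_1)+O(\epsilon)\quad\text{in }H^1(S^1),$$
with $c\to\frac12$ and $\vartheta_1\to0$.

On the main arcs, $g^2=m+O(\epsilon)$ in $C^1$. So, in $L^1$ of these arcs,
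$$\frac{g^2\mu}{2-s}=m-m^2-\frac{m'^2}4+O(\epsilon)=\frac14-c^2+O(\epsilon).$$
Averaging gives $c=\frac12+O(\epsilon)$. Thus $w=|(x-2ta)\cdot e|+O(\epsilon)$ on the main arcs, for a unit vector $e\to e_1$ in the $\bar x$-plane. Since $w_t=O(\epsilon)$ there, $a\cdot e=O(\epsilon)$.

Finally, apply (5.2) along lines parallel to $e$, starting where $(x-2ta)\cdot e=\pm3$. We get $w\ge|x\cdot e|-C\epsilon$ on $A\cap\{r\le2\}$. This proves (5.6) with $U'=|x\cdot e|^\alpha$.

**Step 3: extending the lower bound.** Rename $U'$ as $U$. Put $\xi=(U-u)^+$ and $\ell=\operatorname{dist}(x,\{U=0\})$. By (5.3), (5.5) and (5.6),
$$\|r\xi_r-\alpha\xi\|+\|\nabla''\xi\|\lessapprox\epsilon .$$
Starting from $A\cap\{r\le2\}$, integrate first along rays in $x''$ and then along rays in $r$. Going outward, the Gaussian weight is nonincreasing up to a bounded factor, so only powers of $R$ are lost. Going inward in $r$, use Hardy's inequality
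$$\int_0^2\Big|r^\alpha\int_r^2Z(\lambda)\lambda^{-\alpha-1}d\lambda\Big|^2r\,dr\le C\int_0^2Z^2r\,dr .$$
With $\mathcal C=B_R\times[-3,-1]$, we obtain
$$\int_{\mathcal C}\xi^2\,d\mathfrak m\lessapprox\epsilon^2, \tag{5.8}$$
and the same holds with $B_{R+2}$ in place of $B_R$.

In type 1 we can say more. Let $\ell(x)\le1$, and let $\tilde x$ lie on the same normal half-line, with $1\le\ell(\tilde x)\le2$. By (5.2),
$$\xi(x)\le\alpha\ell(x)^{\alpha-1}(\ell-w)^+(x)\le C\ell(x)^{s/2}\big(\xi(\tilde x)+\epsilon\big).$$
Hence, for $0<h<1$,
$$\int_{\mathcal C\cap\{\ell\ge h\}}\frac{\xi^2}{\ell^2}\,d\mathfrak m\lessapprox\begin{cases}h^{s/2-1}\epsilon^2,&k=1,\\ h^{-2}\epsilon^2,&k=2.\end{cases} \tag{5.9}$$

**Step 4: the energy.** Let $\chi(y)$ be a cutoff equal to $1$ on $B_{R/4}$ and supported in $B_{R/2}$. For almost every $t\in[-2,-1]$, test the equations (4.1) for $V$ and $U$ with $\chi(V-U)$. This is allowed by Lemma 2.2(b). The Gaussian tails are $O(\omega)$, so
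$$\int\zeta^2e(V)\,d\rho-E(U)=\int\chi\big[\mathcal N(V,U)-\tfrac12(V-U)V_\tau\big]d\rho+O(\omega),$$
where
$$\mathcal N(V,U)=F(V)-F(U)-\tfrac12\big(f(V)+f(U)\big)(V-U).$$

The term $\mathcal N$ is the error in the trapezoid rule for the convex function $f$. Where $V\ge U$, this gives $\mathcal N\le-cR^{-C}(V-U)^3$. By Young's inequality, the bracket is at most $CR^C|V_\tau|^{3/2}$ there. Where $V<U$, we bound the term containing $V_\tau$ by (5.8). Averaging in $t$ and using monotonicity,
$$W(z^0,r_j)-E(U)\lessapprox\epsilon^{3/2}+\int_{B_{3R/4}\times[-2,-1]}\mathcal N(u,U)^+\,d\mathfrak m .$$

We have $\mathcal N\le C\xi^2/\ell^2$ where $U/2\le u\le U$, and $\mathcal N\le C(U^\gamma+Uf(u))$ wherever $u<U$. Take $h\le1/R$.

Cover $\{\ell\le2h\}$ by cylinders of radius $h$, with bounded overlap. The weight is comparable to a constant on each. If a cylinder meets $\{u<U\}$, then $u\le Ch^\alpha$ on its double. By Lemma 2.2(b), this region contributes at most $Ch^{s+k}$.

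Cover the rest by cylinders $Q\subset\mathcal C$ of radius comparable to $\ell/R^2$, again with bounded overlap and comparable weights. Suppose $u<U/2$ somewhere in $Q$. The Lipschitz bound for $w$ then gives $u\le\frac34U$ on the double of $Q$. Lemma 2.2(b) yields $\int_Q\mathcal N^+\lessapprox\int_Q\xi^2/\ell^2$. On the other cylinders this inequality holds pointwise.

Now use (5.9), with $h=\epsilon$ if $k=1$ and $h=\epsilon^{2/(s+4)}$ if $k=2$. The integral of $\mathcal N^+$ is $\lessapprox\epsilon^{1+s/2}$ and $\lessapprox\epsilon^{1+s/(s+4)}$, respectively. Both bounds imply (5.1). ∎

## 6. Uniqueness of blow-ups at typical points

Suppose from now on, for a contradiction, that the dimension bound in Theorem A fails. Frostman's lemma for Borel sets in complete separable metric spaces [Ho] gives $d>n-1$ and a probability measure $\nu$, with compact support $S\subset\Sigma\setminus(\Omega\times\mathcal T)$, such that
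$$\nu(E)\le C(\operatorname{diam}E)^d\quad\text{for all Borel sets }E.$$
After restricting $\nu$, Egorov's theorem lets us assume that $W(\cdot,r)\to\Theta$ uniformly on $S$. In particular $\Theta$ is continuous on $S$. Fix $d'\in(n-1,d)$, and take $b$ so large that also $b^{(d-d')/2}>2$. Let $I_j(z)$ be the cube of generation $j$ containing $z$.

**Lemma 6.1.** *Mark at most $b^{d'}$ children of each cube. Then for $\nu$-a.e. $z$, the set of $j$ for which $I_{j+1}(z)$ is unmarked has lower density at least $\eta=(d-d')/(2n+4)$.*

*Proof.* Consider the cubes of generation $J$ that meet $S$ and are reached with at most $\eta J$ unmarked steps. There are at most $C2^Jb^{(d'+(n+2)\eta)J}$ of them. Their total measure is at most $C(2b^{-(d-d')/2})^J$. Apply the Borel–Cantelli lemma. ∎

**Proposition 6.2.** *For $\nu$-a.e. $z$, the whole family $u_{z,r}$ converges on $\{t\le0\}$ to a model as $r\to0$.*

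*Proof.* Call a child $I'$ of $I$ *heavy* if $\nu(I')\ge\theta\nu(I)>0$. Call $I$ *rich* if it has more than $b^{d'}$ heavy children.

The points with at least $\eta J/2$ non-heavy steps among the first $J$ have measure at most $2^J(b^{n+2}\theta)^{\eta J/2}$. Fix $\theta$ so small that this is summable. Apply Lemma 6.1, marking the heavy children of cubes that are not rich. For a.e. $z$, the set of $j$ with $I_j(z)$ rich then has lower density at least $\eta/2$.

By Proposition 5.1, at a.e. $z$ some blow-up is a model, and $\Theta(z)\in\{E(U_0),E(U_1),E(U_2)\}$. By continuity, $\Theta$ takes only these values on $S$. So in Proposition 5.1 we have $\Theta(z^0)=E(U)$ for large $j$. Arguing by contradiction, we find $j_0$ and $C$ such that
$$\mathcal W_j(z^0):=W(z^0,4r_j)-\Theta(z^0)\le C\omega^\sigma$$
for all admissible configurations of generation $j\ge j_0$.

Let $\bar\omega_j(z)$ be the $\nu$-average of $\omega_j$ over $I_j(z)$. Each heavy child contains a point of $S$ with $\omega_j\le\bar\omega_j/\theta$. Use such points as $z^1,\dots,z^N$, integrate in $z^0$, and apply Jensen's inequality. For every rich cube $I$ of generation $j\ge j_0$,
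$$\int_I\mathcal W_j\,d\nu\le C\int_I\bar\omega_j^\sigma\,d\nu. \tag{6.1}$$

Let $N_j(z)$ count the rich cubes among $I_{j_0}(z),\dots,I_j(z)$. It is constant on cubes of generation $j$. Fix $p$ with $1<p<\sigma/(1-\sigma)$. Use $\mathcal W_j=\sum_{i\ge j}\omega_i$, then (6.1), then Young's inequality:
$$\begin{aligned}\sum_{j=j_0}^J\int N_j^p\omega_j\,d\nu&\le\sum_{j=j_0}^J\int(N_j^p-N_{j-1}^p)\mathcal W_j\,d\nu\\&\le C\sum_{j=j_0}^J\int_{\{I_j\text{ rich}\}}N_j^{p-1}\bar\omega_j^\sigma\,d\nu\\&\le\frac12\sum_{j=j_0}^J\int N_j^p\omega_j\,d\nu+C\sum_{m\ge1}m^{p-1/(1-\sigma)} .\end{aligned}$$
The last series converges. Since $N_j\ge cj$ for large $j$, we get $\sum_jj^p\omega_j<\infty$ almost everywhere. As $p>1$, it follows that $\sum_j\sqrt{\omega_j}<\infty$.

Lemma 4.1 now gives $\int^\infty\|\zeta V_\tau\|_{L^2(\rho)}\,d\tau<\infty$. So $V(\cdot,\tau)$ converges, and its limit is the model already found. ∎

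## 7. Excluding types 1 and 2

This is the only section that uses the inequality $v_j\ge u$.

**Proposition 7.1.** *Suppose $u_{z,r}\to U$ on $\{t\le0\}$ as $r\to0$, with $U$ of type 1 or 2. Then there are no $c>0$ and $\mathcal J\subset\mathbb N$ of positive lower density such that $u_{z,r_j}\to U$ locally uniformly on $\{t\le c\}$ along $\mathcal J$.*

*Proof.* Take $z=0$ and drop it from the notation. Let $v$ denote any of the penalized solutions approximating $u$.

*Type 1.* Consider the property
$$v_r^{2/\alpha}\ge x_1^2+\eta\quad\text{on }B_1\times\{1\}. \tag{7.1}$$
We claim that there are $\eta,r_*>0$, independent of $v$, such that for $r\le r_*$ property (7.1) at scale $r$ implies it at scale $2r$.

Suppose this fails for a fixed small $\eta$ along scales tending to $0$. The failure and Lemma 2.1 bound the rescaled functions locally, so a subsequence converges to some $\tilde v$. By (2.1) and (2.2), $\tilde v^{2/\alpha}-x_1^2$ is supercaloric, with at most quadratic growth. It is nonnegative at $t=0$ because $v\ge u$, and hence for all $t\ge0$. By (7.1), it is at least $c\eta$ on $B_3\times[2,4]$. In that cylinder,
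$$(\partial_t-\Delta)(\tilde v-U_1)\ge f(U_1)-f(\tilde v)\ge c\,\eta^{(\alpha-2)/2}\chi_{\{|x_1|\le c\sqrt\eta\}} .$$
The Dirichlet heat kernel of $B_3$ gives $\tilde v-U_1\ge c\eta^{(\alpha-1)/2}$ on $\overline{B_2}\times\{4\}$. There,
$$\tilde v^{2/\alpha}-x_1^2\ge(\tilde v-U_1)^{2/\alpha}\ge c\eta^{1-1/\alpha}>4\eta,$$
provided $\eta=\eta(n,\gamma)$ is small. This contradicts the failure of (7.1) at scale $2r$ and proves the claim.

Since $v(0)>0$, property (7.1) holds for all sufficiently small $r$, and hence for all $r\le r_*$. Letting $v\to u$ gives $w(0,t)^2\ge\eta t$ for small $t>0$. This proves the proposition for type 1.

*Type 2.* Suppose $\mathcal J$ exists. Multiplying all $r_j$ by a constant, we may take $c=1$. Choose $M$ with $c_2(M-2)>L$, let $B=B_1(Me_1)$, and put
$$\psi_j=v_{r_j}-u_{r_j}\ge0,\qquad m_j=\inf_B\psi_j(\cdot,1).$$
Then $\psi_j\ge b^{-\alpha}m_{j+1}$ on $b^{-1}B\times\{b^{-2}\}$. Where $u_{r_j}>0$,
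$$(\partial_t-\Delta)\psi_j\ge f(u_{r_j})-f(u_{r_j}+\psi_j)\ge0. \tag{7.2}$$
For large $j$, the Lipschitz bound gives $u_{r_j}>0$ in the tube $\{x\in\sqrt t\,B_2(Me_1),\ b^{-2}\le t\le1\}$. The weak Harnack inequality then yields
$$m_j\ge c_1m_{j+1}. \tag{7.3}$$

At the scales in $\mathcal J$ we gain much more. The potential $|f'(U_2)|$ is a positive multiple of $|\bar x|^{-2}$, and Hardy's inequality for this weight fails in the plane. So there is a bounded domain $G\Subset\{\bar x\ne0\}$ with a Dirichlet eigenfunction $0<\varphi\le1$ satisfying
$$\Delta\varphi+\tfrac12|f'(U_2)|\varphi=\lambda\varphi,\qquad\lambda>0.$$

Fix a small $h$, and let $j\in\mathcal J$ be large depending on $h$. A Harnack chain of length $C\log(1/h)$, with radii comparable to $|\bar x|$, gives $\psi_j\ge h^Cm_{j+1}$ on $hG\times\{\frac13\}$.

On $hG\times[\frac13,\frac23]$, the middle term of (7.2) is at least $\frac12|f'(U_2)|\min(\psi_j,c_h)$. Compare there with $\kappa e^{\lambda(t-1/3)/h^2}\varphi(x/h)$, where $\kappa=\min(h^Cm_{j+1},\,c_he^{-\lambda/(3h^2)})$. A second Harnack chain, back to $B\times\{1\}$, gives
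$$m_j\ge h^C\min\big(e^{\lambda/(3h^2)}h^Cm_{j+1},\ c_h\big).$$
So for every $\Lambda$ there is $c_\Lambda>0$ such that $m_j\ge\min(\Lambda m_{j+1},c_\Lambda)$ for all large $j\in\mathcal J$. All constants and thresholds are independent of $v$.

Put $\Lambda_j=\Lambda$ for $j\in\mathcal J$, and $\Lambda_j=c_1$ otherwise. Since $\mathcal J$ has positive lower density, we can choose $\Lambda$ with $\prod_{j<J}\Lambda_j\to\infty$. For each $v$ we have $m_J\to\infty$, because $v(0)>0$. Iterating down to a fixed large index $j_1$ gives
$$m_{j_1}\ge c_\Lambda\inf_{J\ge j_1}\prod_{j_1\le j<J}\Lambda_j>0 .$$
This bound is independent of $v$, which contradicts $v\to u$. ∎

**Corollary 7.2.** *$\nu$-almost every point belongs to $\Sigma_0$.*

*Proof.* Otherwise there is a compact $S'\subset S$ of positive measure on which $u_{z,r}$ converges, uniformly in $z$, to models of type 1 or 2.

For a cube $I$ of large generation $j$ meeting $S'$, let $z^*=(x^*,t^*)$ be a latest point of $S'\cap\overline I$. All points of $S'\cap I$ are zeros of $u$ at times at most $t^*$. They therefore lie within $o(r_j)$ of a spatial hyperplane through $x^*$. Mark the children that contain a point of $S'$ with $t\ge t^*-(\delta r_{j+1})^2$. There are at most $C_nb^{n-1}\le b^{d'}$ of them.

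By Lemma 6.1, for a.e. $z=(x,t)\in S'$ there is a set $\mathcal J$ of positive lower density along which $t^*-t\ge(\delta/b)^2r_j^2$. By uniform convergence at $z^*$, every limit of $u_{z,r_j}$ along $\mathcal J$ is stationary up to time $(\delta/b)^2$. It therefore equals the model at $z$ up to that time. This contradicts Proposition 7.1. ∎

## 8. Excluding type 0

Let $z\in\Sigma_0$, so that $V\to k:=s^{\alpha/2}$. Let $\Phi$ be a smooth increasing function of $V^{2/\alpha}\in[0,\infty)$ that equals $V-k$ for $V\ge k/2$. Put $\psi=\zeta\Phi$. For large $\tau$,
$$\psi_\tau=\mathcal L\psi+\psi+h,\qquad |h|\le C\min(|\psi|,\psi^2)+h_0,\qquad \|h_0\|_{L^4(\rho)}\le\varepsilon(\tau):=e^{-c_0e^\tau}, \tag{8.1}$$
where $c_0=r_0^2/20$.

Indeed, where $V\ge k/2$ this follows from (4.1) and $\frac\alpha2-f'(k)=1$. Where $V\le k/2$, Lemma 2.2(c) shows that $h$ is bounded, while $|\Phi|\ge k/2$. The term $h_0$ accounts for the region $|y|\ge r_0e^{\tau/2}$.

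In this section $\|\cdot\|$ is the $L^2(\rho)$ norm. Put
$$M=\|\psi\|,\qquad\lambda=\|\nabla\psi\|^2/M^2,\qquad\kappa=\|h\|/M .$$
The spectrum of $-\mathcal L$ is $\frac12\mathbb N_0$. Where $M>0$, differentiation gives, almost everywhere,
$$|(\log M)'-1+\lambda|\le\kappa,\qquad\lambda'\le\kappa^2-\frac{\|(\mathcal L+\lambda)\psi\|^2}{M^2}\le\kappa^2-\operatorname{dist}\big(\lambda,\tfrac12\mathbb N_0\big)^2. \tag{8.2}$$
We use three bounds on $\kappa$:
$$\kappa\le C+\varepsilon/M, \tag{8.3}$$
$$\kappa\le C\sup\nolimits_{B_R}|\psi|+C\sqrt{1+\lambda}/R+\varepsilon/M\quad(R\ge1), \tag{8.4}$$
$$\kappa(\tau)\le\big[C(M+\varepsilon)^2(\tau-2)+\varepsilon(\tau)\big]/M(\tau). \tag{8.5}$$
The first is immediate. The second uses the Gaussian inequality $\||y|\psi\|\le C(\|\psi\|+\|\nabla\psi\|)$. The third uses $(\partial_\tau-\mathcal L)|\psi|\le C|\psi|+h_0$ and Nelson's hypercontractive bound $\|e^{2\mathcal L}\|_{L^2(\rho)\to L^4(\rho)}\le1$ from [N].

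**Lemma 8.1.** *If $z=(x_0,t_0)\in\Sigma_0$ and $t_0\notin\mathcal T$, there are $C$ and $\tau_0$ such that*
$$\lambda\le C,\qquad M\ge e^{-C\tau},\qquad -C\le(\log M)'\le\tfrac13\qquad\text{for }\tau\ge\tau_0. \tag{8.6}$$

*Proof.* We first show that (8.6) holds whenever $M/\varepsilon^{1/4}$ is unbounded.

In that case there are arbitrarily large $\tau_*$ at which this ratio exceeds $1$ and has nonnegative derivative. By (8.2) and (8.3), $\lambda(\tau_*)\le\frac{c_0}4e^{\tau_*}+C$. For $\tau\ge\tau_*$, as long as $M\ge\varepsilon$, we have $\lambda'\le C$. Hence
$$(\log M)'\ge-\tfrac{c_0}4e^{\tau_*}-C(1+\tau-\tau_*)>(\log\varepsilon)' .$$
So $M\ge\varepsilon$ persists. For large $\tau$ it follows that
$$\lambda\le C\tau,\qquad M\ge e^{-C\tau^2},\qquad M(\tau-2)\le e^{C\tau}M(\tau).$$

If $\lambda\to\infty$, then $M$ decays faster than every exponential. By (8.5), $\kappa^2$ is then integrable, so $\lambda$ is bounded by (8.2). This is a contradiction. Hence $\liminf\lambda<\infty$.

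By (8.2) and (8.4), at late times $\lambda$ cannot cross any given level in $\frac14+\frac12\mathbb N_0$ upward. So $\lambda$ is bounded, and $\kappa\to0$. If $\lambda<\frac34$ at a late time, it stays at most $\frac34$, and $M$ grows exponentially. This contradicts $M\to0$. Thus eventually $\lambda\ge\frac34$, and (8.6) follows.

It remains to exclude $M\le C\varepsilon^{1/4}$. In that case the unweighted integral of $\Phi^2$ over $\{|y|\le\frac{r_0}5e^{\tau/2}\}$ is $O(e^{-ce^\tau})$. By the Lipschitz bound, every $(x_1,t_0)$ with $|x_1-x_0|\le r_0/10$ then lies in $\Sigma_0$. Its function $M$ decays faster than every exponential, so (8.6) fails there. Hence that point also satisfies $M\le C\varepsilon^{1/4}$.

The radius $r_0$ can be chosen uniformly along any compact path in $\Omega$. Since $\Omega$ is connected, $t_0\in\mathcal T$, contrary to assumption. ∎

**End of the proof of the dimension bound.** By Corollary 7.2, Lemma 8.1 and Egorov's theorem, there is a compact $S'\subset S\cap\Sigma_0$ of positive measure with two properties. The convergence $u_{z,r}\to U_0$ is uniform on $S'$, and (8.6) holds on $S'$ with fixed constants. By (8.4), $\kappa\to0$ uniformly on $S'$.

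Take any $z_i\in S'$ and $r_i=e^{-\tau_i/2}\to0$, and put $M_i=M_{z_i}(\tau_i)$. The embedding $H^1(\rho)\subset L^2(\rho)$ is compact. So a subsequence of $\psi_{z_i}(\cdot,\tau_i+\cdot)/M_i$ converges in $C_{loc}(\mathbb R;L^2(\rho))$ to a nonzero solution of $\psi_\tau=\mathcal L\psi+\psi$.

By (8.6), this limit is a finite sum of Hermite modes of degree at least $2$. In the original variables,
$$\frac{u_{z_i,r_i}-U_0}{M_i}\to(-t)^{\alpha/2-1}p(x,t)\quad\text{in }L^2_{loc}(\{t<0\}), \tag{8.7}$$
where $p$ is a nonzero caloric polynomial with $p(0)=0$ and $\nabla p(0)=0$. In particular $\nabla p(\cdot,0)\not\equiv0$.

We have $\mathcal H^d(S')>0$. By [F, 2.10.19], some $z_0\in S'$ has positive upper density for the Hausdorff content $\mathcal H^d_\infty$. This content is upper semicontinuous under Hausdorff convergence of compact sets. So along some $r_i\to0$, the rescalings of $S'$ about $z_0$, intersected with the closed unit ball, converge to a set $S_\infty$ with $\mathcal H^d_\infty(S_\infty)>0$. Let $p_0$ be the polynomial in (8.7) for the constant sequence $z_0$.

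Let $(\hat x,\hat t)\in S_\infty$ be the limit of rescaled points $z_i\in S'$. Then $\hat t=0$. Otherwise, uniform convergence to $U_0$ at the later of $z_0$ and $z_i$ would make $u$ positive at the earlier one.

Let $p$ be the polynomial in (8.7) for the sequence $z_i$. Take spatial gradients in (8.7), which removes $U_0$. The two sequences of gradients differ only by a translation and a scalar factor, and both limits are nonzero. Hence $\nabla p_0(\hat x+\cdot,\cdot)$ is a multiple of $\nabla p$, and so $\nabla p_0(\hat x,0)=0$. Therefore
$$S_\infty\subset\{x:\nabla p_0(x,0)=0\}\times\{0\}.$$
This is a proper algebraic subset of one time slice. Its dimension is at most $n-1<d$, a contradiction. The dimension bound is proved for $n\ge2$. ∎

## 9. Consequences and sharpness

**The remaining assertions.** For $n=1$, add a dummy space variable and use $\dim_P(E\times\mathbb R)\ge\dim_PE+1$.

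Fix $x_0\in\Omega$. Each $t\in\mathcal T$ is the right endpoint of a component of $\{t:u(x_0,t)>0\}$. So $\mathcal T$ is at most countable.

Projection onto the time axis sends sets of parabolic diameter $r$ to sets of diameter at most $r^2$. This gives assertion 1. Assertion 2 follows from the slicing inequality $\int^*\mathcal H^{d-2}(E_t)\,dt\le C\mathcal H^d(E)$, valid for $d\ge2$.

**The bound $n-1$ is attained.** Consider the Cauchy problem with nonzero, continuous, compactly supported data. The barrier in Lemma 2.2(a) shows that $\{u>0\}$ is bounded in space-time. In particular $\mathcal T=\emptyset$.

A latest point of $\overline{\{u>0\}}$ is singular, because near a regular point $u$ is positive at some later times. Take such a solution in one dimension and extend it constantly in $n-1$ further variables. Its singular set contains an $(n-1)$-plane.

**The bound $n-3$ is attained.** In $\mathbb R^3$, the function $U=(c_3|x|)^\alpha$ with $c_3^2=s/(4+s)$ is a stationary solution, and
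$$|f'(U)|=(2-\alpha)(\alpha+1)|x|^{-2}.$$
For $\gamma$ close to $1$ the coefficient is at most $\frac14$. By convexity of $f$, the function $U+\epsilon|x|^{-1/2}$ is then a supersolution in $B_1\setminus\{0\}$. It is bounded away from zero and tends to $+\infty$ at the origin.

By comparison, the maximal solution in $B_1$ with initial and boundary data $U$ lies between $U$ and $U+\epsilon|x|^{-1/2}$ for every $\epsilon>0$. So it equals $U$, and the origin is singular at every time. Adding $n-3$ dummy variables completes the proof of Theorem A. ∎
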